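\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\TT{\mathbb{T}}
\def\P{\mathbb{P}}
\def\B{\mathcal{B}}
\def\M{\mathcal{M}}
\def\W{\mathcal{W}}
\def\La{\Lambda}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\title[Partial Fourier sums along arbitrary subsequences]{On the pointwise convergence of partial Fourier sums along arbitrary subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lie proved that $\|\sup_{n\in\La}|S_nf|\|_{1,\infty}\lesssim\|f\|_1\log\log(10+\|f\|_\infty/\|f\|_1)$ when $\La\subset\N$ is lacunary. We give upper and lower bounds valid for every $\La$, in terms of the number of elements of $\La$ that fit into a large spectrum. They extend Lie's estimate to lacunary sets of any finite order, with the sharp dependence on the order, and they characterize the sets for which it holds with some power of $\log\log$. For sets of finite order we find the necessary and sufficient condition on the distribution of $f$ that guarantees a.e. convergence. The construction proving necessity also gives an everywhere divergent Fourier series in $\Phi(L)$ whenever $\Phi(t)=o(t\sqrt{\log t\,\log\log\log t})$. This disproves Lie's $L\sqrt{\log L}$ conjecture.
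\end{abstract}

\maketitle

\section{\bf Introduction}

This paper continues the study, begun in \cite{ko2}, \cite{DL} and \cite{L1}, of the behavior near $L^1(\TT)$ of
$$S_\La f:=\sup_{n\in\La}|S_nf|\,.$$
Here $\TT=\R/\Z$, $S_nf$ is the $n$-th partial Fourier sum, and $\La\subseteq\N$ is infinite.

We first recall the case $\La=\N$. Kolmogorov \cite{Kol} found an a.e. divergent Fourier series in $L^1$. Carleson \cite{Ca} and Hunt \cite{Hu} proved a.e. convergence in $L^p$ for $p>1$, and Antonov \cite{An} in $L\log L\log\log\log L$. A recent preprint \cite{OA}, which we do not use, announces it in $L\log L$. In the other direction, Konyagin \cite{ko0} obtained everywhere divergence in $\Phi(L)$ for $\Phi(t)=o(t\sqrt{\log t/\log\log t})$. Gabdullin \cite{Ga} has just reached $\Phi(t)=o(t\sqrt{\log t})$, matching Bochkarev's theorem \cite{Bo} for the Walsh system. This is the threshold predicted by

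\medskip
\noindent\textbf{Conjecture.} (Lie, \cite[Conjecture 1]{L3}) \textit{The Carleson operator maps $L\sqrt{\log L}$ into $L^{1,\infty}$.}
\medskip

For any $\La$, Konyagin \cite{ko2} proved divergence along $\La$ when $\Phi(t)=o(t\log\log t)$. He conjectured \cite{ko1} that $L\log\log L$ suffices for convergence if $\La$ is lacunary. After the work of Do and Lacey \cite{DL} on the Walsh model, Lie \cite{L1} showed that for lacunary $\La$
\beq\label{lie}
\|S_\La f\|_{1,\infty}\le C_\La\|f\|_1\log\log\Big(10+\frac{\|f\|_\infty}{\|f\|_1}\Big)\,.
\eeq
He deduced convergence in a quasi-Banach space $\W\supset L\log\log L\log\log\log L$. Di Plinio \cite{DP} observed that $\W$ contains $L\log\log L\log\log\log\log L$. Lie \cite{L2} then proved that this last space is optimal among Lorentz spaces with a sufficiently regular fundamental function, so that Konyagin's conjecture is false. He also showed that the $\W$-norm is attained, up to constants, on a family of step functions, and he formulated the following

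\medskip
\noindent\textbf{Problem.} (\cite[Open Problem B, part 2]{L2}) \textit{Characterize the rearrangement invariant quasi-Banach spaces that $S_\La$ maps into $L^{1,\infty}$ for all lacunary $\La$.}
\medskip

We will remove the lacunarity hypothesis from \eqref{lie}, solve the Problem, and disprove the Conjecture. For $A\ge1$ set
$$\Psi_\La(A):=\sup\{\|S_\La f\|_{1,\infty}:\ \|f\|_1\le1,\ \|f\|_\infty\le A\}\ \ge 1\,.$$
Thus \eqref{lie} says that $\Psi_\La(A)\le C_\La\log\log(10+A)$.

An \textit{$(A,\ell)$-atom} is a function $h$ on $\R$, supported in an interval of length $\ell\le1$, with $\|h\|_1\le1$ and $\|h\|_\infty\le A/\ell$. For $0<\sigma\le1$, let $N_\La(A,\sigma)$ be the largest cardinality of a set $\Gamma\subset\La$ such that, for some $\ell$ and some $(A,\ell)$-atom $h$,
\beq\label{defN}
\Gamma\ \text{is $\ell^{-1}$-separated}\qquad\text{and}\qquad|\hat h(n)|\ge\sigma\ \text{ for all }n\in\Gamma\,.
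\eeq
We call $\La$ \textit{thin} if $N_\La(A,\frac12)$ is bounded by a fixed power of $\log(10+A)$.

A subset of $\R$ is \textit{lacunary of order $0$} if it has at most one point. It is \textit{lacunary of order $d$} if, for some $\xi_0\in\R$, its intersection with each interval $\xi_0\pm[2^k,2^{k+1})$, $k\in\Z$, is lacunary of order $d-1$. A set of $r$ points has order $r-1$, so every lacunary sequence has finite order. The set $\La_d$ of positive integers with at most $d$ nonzero binary digits has order $d$.

\medskip
\noindent\textbf{Main Theorem.} \textit{There are absolute constants $c,C>0$ such that for every infinite $\La\subseteq\N$ and every $A\ge1$
\beq\label{main}
c\sup_{0<\sigma\le1}\sigma\sqrt{\log N_\La(A,\sigma)}\ \le\ \Psi_\La(A)\ \le\ C\int_0^1\log\big(2+N_\La(A,\sigma)\big)\,d\sigma\,.
\eeq
Moreover:}

\textit{i) Estimate \eqref{lie} holds for every thin set. The function $\Psi_\La(A)$ grows at most like a power of $\log\log A$ if and only if $\log N_\La(A,\frac12)$ does.}

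\textit{ii) If $\La$ is lacunary of order $d$, then $\La$ is thin and $\Psi_\La(A)\le Cd\log\log(10+A)$. Conversely, $\Psi_{\La_d}(A)\ge c\,d\log\log A$ whenever $A\ge C$ and $d\le(\log A)^{1/3}$.}
\medskip

For $\La=\N$ the two sides of \eqref{main} are $\sqrt{\log A}$ and $\log A$, the bounds behind \cite{Ga} and \cite{An}. We do not close this gap. For thin sets, however, the convergence problem has an exact answer. Write $g\prec f$ if $|\{|g|>t\}|\le|\{|f|>t\}|$ for all $t\ge0$, and for $m\ge1$ put
$$E_m:=\{\exp(e^{2^m})\le|f|<\exp(e^{2^{m+1}})\}\,,\qquad b_m:=2^m\int_{E_m}|f|\,.$$

\begin{theorem}\label{exact}
Let $\La$ be thin and $f\in L^1(\TT)$. Then $S_ng\to g$ a.e. along $\La$ for every $g\prec f$ if and only if
\beq\label{entropy}
\sum_{m:\,b_m>0}b_m\log\Big(e+\frac1{b_m}\Big)<\infty\,.
\eeq
If \eqref{entropy} fails, then for every infinite $\La$, thin or not, there is $g\prec f$ with $S_\La g=\infty$ a.e.
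\end{theorem}

This solves the Problem: the spaces in question are exactly those contained in $\W$ (see Section 6). The same construction, applied to the full sequence, gives

\begin{theorem}\label{full}
Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with
$$\Phi(t)=o\big(t\sqrt{\log t\,\log\log\log t}\,\big)\qquad\text{as }t\to\infty\,.$$
Then there is $g\in L^1(\TT)$ with $\int\Phi(|g|)<\infty$ and $\sup_n|S_ng(x)|=\infty$ for every $x$. In particular, the Conjecture is false.
\end{theorem}

We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. An interval $J$ has center $c(J)$, and $w_J(x):=(1+|x-c(J)|/|J|)^{-10}$. Implicit constants are absolute, except that they may depend on $\La$ when a growth condition on $N_\La$ is assumed.

\section{Discretization of the operator}

Fix $f$ with $\|f\|_1\le1$ and $\|f\|_\infty\le A$, and denote by $\mathcal E$ the integral in \eqref{main}. Let $F$ equal the periodic extension of $f$ on $[-1,2]$ and $0$ elsewhere. Let $\Pi_\xi$ be the Fourier projection onto $(-\infty,\xi]$. On $[-\frac12,\frac12]$ the Dirichlet kernel is $\frac{\sin2\pi nt}{\pi t}+O(1)$, so on $[0,1]$
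$$S_nf=\Pi_nF+\overline{\Pi_n\overline F}-f+O(1)\,.$$
It is therefore enough to bound $\sup_{n\in\La}|\Pi_nF|$ in $L^{1,\infty}[0,1]$.

Given $G\subset[0,1]$ of positive measure, set
$$\lambda:=12/|G|\,,\qquad\Omega:=\{MF>\lambda\}\,,$$
where $M$ is the uncentered maximal operator. Then $|\Omega|\le|G|/2$. By the usual dualization of $L^{1,\infty}$, we must show that $|\int_E\Pi_{n(x)}F(x)\,dx|\lesssim\mathcal E$ for every $E\subset G\setminus\Omega$ and every measurable $n(\cdot)$ taking finitely many values in $\La$.

We use the model of Lacey and Thiele \cite{LT}. A tile $P=[\omega_P,I_P]$ is a pair of dyadic intervals with $|\omega_P||I_P|=1$. The lower and upper halves of $\omega_P$ are $\omega_P^-$ and $\omega_P^+$. Fix a Schwartz function $\phi$ with $\chi_{[-0.09,0.09]}\le\hat\phi\le\chi_{[-0.1,0.1]}$, and let
$$\phi_P(x):=|I_P|^{-1/2}\phi\Big(\frac{x-c(I_P)}{|I_P|}\Big)e\big(c(\omega_P^-)x\big)\,,\qquad E(P):=\{x\in E:\ n(x)\in\omega_P^+\}\,.$$
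For a finite set of tiles $\P$ put
$$\B_\P(g):=\sum_{P\in\P}|\langle g,\phi_P\rangle|\,|\langle\phi_P,\chi_{E(P)}\rangle|\,.$$
By \cite[Section 2]{LT}, $\Pi_\xi$ is a constant multiple of a weak limit of averages of the operators $\sum_P\chi_{\omega_P^+}(\xi)\langle\cdot,\phi_P\rangle\phi_P$. The averages are over translates and dilates of the grids and do not depend on $\xi$. Nothing below depends on the choice of grids, so the upper bound in \eqref{main} reduces to
\beq\label{goal}
\B_\P(F)\lesssim\mathcal E\,.
\eeq

A \textit{$2$-tree} with top $I_T$ is a set $T$ of tiles such that all $I_P$ lie in the dyadic interval $I_T$ and all $\omega_P^+$ share a point. The \textit{energy} of $g$ on $\P$ is the supremum over $2$-trees $T\subset\P$ of
$$\Big(\frac1{|I_T|}\sum_{P\in T}|\langle g,\phi_P\rangle|^2\Big)^{1/2}\,.$$
It is always $\lesssim\|g\|_\infty$: use Bessel's inequality for $g\chi_{3I_T}$ and the decay of $\phi$ for the rest of $g$.

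Suppose that $g\in L^2$ has energy at most $\varepsilon$ on $\P$. Iterating the mass and energy propositions of \cite[Section 3]{LT} splits $\P$, up to tiles contributing zero, into families $\P_j$, $j\in\Z$. Each $\P_j$ is a union of trees whose tops have total length $\lesssim2^j$; it has mass $\lesssim\min(1,2^{-j}|E|)$ and energy $\lesssim\min(\varepsilon,2^{-j/2}\|g\|_2)$. The tree estimate stated there bounds the contribution of a tree by the product of its mass, its energy and the length of its top. Hence
\beq\label{LT}
\B_\P(g)\lesssim\sum_{j\in\Z}\min(2^j,|G|)\min(\varepsilon,2^{-j/2}\|g\|_2)\lesssim\varepsilon|G|\log\Big(2+\frac{\|g\|_2^2}{\varepsilon^2|G|}\Big)\,.
\eeq
We need nothing else from time-frequency analysis.

\section{Decomposition of the tiles and of the function}

\subsection{The tiles}
Tiles with $\omega_P^+\cap\La=\emptyset$ contribute nothing, and we discard them. We split the others into $\P_{in}$, where $I_P\subset\Omega$, and $\P_{out}$, where $I_P\not\subset\Omega$.

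\subsection{The function}
Partition $\Omega$ into Whitney intervals $I$, with $2|I|\le\dist(I,\Omega^c)\lesssim|I|$. The intervals $3I\subset\Omega$ have bounded overlap, and $\int_I|F|\le C_1\lambda|I|$ for an absolute $C_1\ge1$. With $\ell_I:=3|I|$, the function
$$h_I:=F\chi_I/(C_1\lambda\ell_I)$$
is an $(A,\ell_I)$-atom. Let $\eta_I$ be a standard smooth cutoff, equal to $1$ on $I$ and supported in $2I$. Expanding in a Fourier series on $3I$ gives
$$F\chi_I(x)=C_1\lambda\,\eta_I(x)\sum_{k\in\Z}\hat h_I(k/\ell_I)\,e(kx/\ell_I)\,.$$
We sort the terms by their size, discounted by their distance from $\La$. For $\sigma=\frac12,\frac14,\dots$ let
$$K_{I,\sigma}:=\Big\{k:\ \sigma<\frac{|\hat h_I(k/\ell_I)|}{1+\dist(k,\ell_I\La)}\le2\sigma\Big\}\,,$$
$$g_{I,\sigma}(x):=\eta_I(x)\sum_{k\in K_{I,\sigma}}\hat h_I(k/\ell_I)\,e(kx/\ell_I)\,,\qquad g_\sigma:=\sum_Ig_{I,\sigma}\,.$$
By Parseval's identity and bounded overlap, $F\chi_\Omega=C_1\lambda\sum_\sigma g_\sigma$ in $L^2$. Thus
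\beq\label{split}
\B_\P(F)\le\B_{\P_{in}}(F)+\B_{\P_{out}}(F\chi_{\Omega^c})+C_1\lambda\sum_\sigma\B_{\P_{out}}(g_\sigma)\,.
\eeq

\section{The proof of the Main Theorem}

\subsection{The upper bound}
Recall that $\lambda|G|=12$, and note that $N_\La(A,\sigma)$ is nonincreasing in $\sigma$. So \eqref{goal} follows from \eqref{split} and the next two propositions.

\begin{prop}\label{easy}
$\B_{\P_{in}}(F)+\B_{\P_{out}}(F\chi_{\Omega^c})\lesssim1$.
\end{prop}

\begin{prop}\label{hard}
$\B_{\P_{out}}(g_\sigma)\lesssim\sigma|G|\log\big(2+\sigma^{-4}N_\La(A,\sigma/2)\big)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{easy}]
Fix a dyadic $J\subset\Omega$ and let $r_J:=1+\dist(J,\Omega^c)/|J|$. The sets $E(P)$ with $I_P=J$ are disjoint subsets of $\Omega^c$. These tiles therefore contribute
$$\lesssim\frac1{|J|}\int|F|w_J\cdot\int_{\Omega^c}w_J\lesssim r_J\lambda\cdot r_J^{-9}|J|\,.$$
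In a component $V$ of $\Omega$, the sum of $r_J^{-8}$ over the intervals of a given length is $O(1)$, and the possible lengths sum to at most $2|V|$. Hence $\B_{\P_{in}}(F)\lesssim\lambda|\Omega|\lesssim1$.

For the second term apply \eqref{LT}, using $\|F\chi_{\Omega^c}\|_\infty\le\lambda$ and $\|F\chi_{\Omega^c}\|_2^2\le3\lambda$.
\end{proof}

Proposition \ref{hard} is immediate from \eqref{LT} and the following two lemmas.

\begin{lemma}
$\|g_\sigma\|_2^2\lesssim\sigma^{-2}N_\La(A,\sigma/2)\,|G|$.
\end{lemma}

\begin{proof}
Since $|\hat h_I|\le1$, it suffices to show that $\#K_{I,\sigma}\lesssim\sigma^{-2}N_\La(A,\sigma/2)$. Write each $k\in K_{I,\sigma}$ as $\ell_In_k+\beta_k$, with $n_k\in\La$ and $|\beta_k|\le1/\sigma$. Divide $K_{I,\sigma}$ into $O(\sigma^{-2})$ classes, in each of which $k$ has fixed parity and $|\beta_k-\beta|\le\sigma/20$ for a fixed $\beta$.

Within a class the $n_k$ are $\ell_I^{-1}$-separated. As $|\hat h_I|$ is $\pi\ell_I$-Lipschitz, we also have $|\hat h_I(n_k+\beta/\ell_I)|\ge\sigma/2$. Now apply the definition of $N_\La$ to the atom $e(-\beta x/\ell_I)h_I(x)$.
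\end{proof}

\begin{lemma}\label{energy}
The energy of $g_\sigma$ on $\P_{out}$ is $O(\sigma)$.
\end{lemma}

\begin{proof}
Let $T\subset\P_{out}$ be a $2$-tree. The intervals $\omega_P^+$, $P\in T$, are nested, and the smallest one meets $\La$. So they all contain some $n_0\in\La$. Put
$$u_I(x):=e(-n_0x)g_{I,\sigma}(x)\,,\qquad\psi_P(x):=e(-n_0x)\phi_P(x)\,.$$
For $k\in K_{I,\sigma}$ we have $|\hat h_I(k/\ell_I)|\le2\sigma(1+|k-\ell_In_0|)$. Integrating by parts three times and summing in $k$, we get for smooth $\psi$
\beq\label{distr}
|\langle u_I,\psi\rangle|\lesssim\sigma|I|\max_{0\le r\le3}|I|^r\sup_{3I}|\psi^{(r)}|\,.
\eeq
In particular $m_I:=|I|^{-1}\int u_I=O(\sigma)$. The function $e(n_0x)\sum_Im_I\chi_I(x)$ is bounded by $C\sigma$, so it has energy $O(\sigma)$.

It remains to treat $u_I':=u_I-m_I\chi_I$. This function obeys \eqref{distr}. Since it has mean zero, we may subtract $\psi(c(I))$ from $\psi$ and omit the term $r=0$.

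Let $P\in T$, $J=I_P$, and $\tau(x):=1+|x-c(J)|/|J|$. For $r\le3$ we have $|\psi_P^{(r)}|\lesssim|J|^{-1/2-r}\tau^{-20}$. Because $J$ meets $\Omega^c$, we have $\tau\ge|I|/|J|$ on $3I$, and so $\tau$ varies by a bounded factor on $3I$. Therefore
$$\beta_P:=\sum_I|\langle u_I',\psi_P\rangle|\lesssim\sigma|J|^{-1/2}\sum_I\min\Big(\frac{|I|}{|J|},\frac{|J|}{|I|}\Big)\int_Iw_J\lesssim\sigma|J|^{1/2}\,.$$
Each $J$ belongs to at most one tile of $T$. The sum of $w_J(x)$ over the $J\subset I_T$ of a given length is $\lesssim(1+\dist(x,I_T)/|I_T|)^{-9}$. Multiplying the two bounds for $\beta_P$, we conclude that
$$\sum_{P\in T}\beta_P^2\lesssim\sigma^2\sum_I\int_I\sum_{J\subset I_T}\min\Big(\frac{|I|}{|J|},\frac{|J|}{|I|}\Big)w_J\lesssim\sigma^2|I_T|\,.$$
\end{proof}

\subsection{The lower bound}
Suppose that $f$ is supported in an interval of length at most $\frac12$, and that $y$ lies in this interval but outside the support of $f$. The formula for the Dirichlet kernel gives
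\beq\label{kernel}
2\pi|S_nf(y)|=|e(2ny)T_nf(y)-T_{-n}f(y)|+O(\|f\|_1)\,,
\eeq
where
$$T_nf(y):=\int\frac{f(x)e(-nx)}{y-x}\,dx\,.$$
We will combine this with the fact that, for complex $z,z'$,
\beq\label{half}
|e(t)z-z'|\ge|z|\quad\text{for all $t$ in some half of }\TT\,.
\eeq

Let $D\ge2$. A matrix $U=(U(i,j))_{0\le i,j<D}$ with unimodular entries is \textit{good} if
$$\Re\sum_{i\ne j}\frac{U(i,j)}{i-j}\ge\frac12D\log D\,.$$
Note that $D\log D\le\sum_{i\ne j}|i-j|^{-1}\le2D\log D$. In particular the \textit{sign matrix}, equal to $1$ for $i\ge j$ and to $-1$ for $i<j$, is good.

\begin{lemma}\label{hash}
Let $d\ge1$ and $s\ge2$ be integers, and put $D=s^d$, $R=13d^2s$, $p=4^R$. There are integers $\nu_i\le p^{3/4}$, each a sum of $d$ powers of $2$, and numbers $\theta_j\in[0,1)\cap p^{-1}\Z$, such that the $D\times D$ matrix $e(-\nu_i\theta_j)$ is good.
\end{lemma}

\begin{proof}
Regard $0,\dots,D-1$ as the leaves, from left to right, of the $s$-ary tree of depth $d$. Let $\mathcal A_i$ be the set of the $d$ non-root vertices on the path to $i$. Let $\mathcal A_j'$ be the set of all left siblings of vertices of $\mathcal A_j$. Then $\mathcal A_i\cap\mathcal A_j'$ has one element if $i<j$, and is empty otherwise.

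Give the vertices independent uniform labels $r(v)\in\{1,\dots,R\}$, and set
$$\nu_i:=\sum_{v\in\mathcal A_i}2^{r(v)}\,,\qquad\theta_j:=\sum_{u\in\mathcal A_j'}2^{-r(u)-1}\pmod1\,.$$
In the product $\nu_i\theta_j$, a pair $u=v$ contributes $\frac12$. Each of the at most $d^2s$ other pairs satisfies
$$\mathbb E\,\|2^{r(v)-r(u)-1}\|\le\frac1R\sum_{t\ge0}2^{-t-1}=\frac1R\,.$$
So $\mathbb E\,|e(-\nu_i\theta_j)-\operatorname{sgn}(i-j)|\le2\pi/13<\frac12$ for $i\ne j$, and some labeling gives a good matrix.
\end{proof}

\begin{lemma}\label{one}
Let $U$ be a good $D\times D$ matrix and $h$ an $(A,\ell)$-atom, with $10D\ell\le1$. Suppose that there are $n_i\in\La$, $x_j\in[5j\ell,(5j+1)\ell]$ and unimodular $\zeta_j$ such that, for all $i,j$,
$$n_i\ell\ge1\,,\qquad|\hat h(n_i)|\ge\sigma\,,\qquad|\zeta_je(-n_ix_j)-U(i,j)|\le\tfrac1{10}\,.$$
Then $\Psi_\La(A)\gtrsim\sigma\log D$.
\end{lemma}

\begin{proof}
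We may assume that $h$ is supported in $[0,\ell]$. Let $f_0:=\ell\sum_j\zeta_jh(\cdot-x_j)$. It is supported in $[0,5D\ell]$, with $\|f_0\|_\infty\le A$ and $\|f_0\|_1\le D\ell$. On $J_i:=[(5i+3)\ell,(5i+4)\ell]$ we have
$$T_{\pm n_i}f_0=\frac{\hat h(\pm n_i)}5\sum_{j\ne i}\frac{\zeta_je(\mp n_ix_j)}{i-j}+O(1)\,.$$
With the upper sign, the sums over $j$ are $O(\log D)$, and the average over $i$ of their real parts is at least $\frac3{10}\log D$. So they have modulus $\gtrsim\log D$ for a positive proportion of the $i$. Each $J_i$ contains at least two periods of $e(2n_iy)$. By \eqref{kernel} and \eqref{half}, $S_\La f_0\ge c\sigma\log D-C$ on a subset of $[0,5D\ell]$ of measure $\gtrsim D\ell$.

Now let $f:=\sum_r\pm f_0(\cdot-5D\ell r)$, with $0\le r<\lfloor(5D\ell)^{-1}\rfloor$ and independent random signs. Then $\|f\|_1\le1$ and $\|f\|_\infty\le A$. Flipping the $r$-th sign shows that $S_\La f(y)\ge S_\La f_0(y-5D\ell r)$ with probability at least $\frac12$. For some choice of signs, therefore, $S_\La f\ge c\sigma\log D-C$ on a set of measure $\gtrsim1$. Since $\Psi_\La\ge1$, the lemma follows.
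\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{main}]
Let $\Gamma$, $h$, $\ell$ satisfy \eqref{defN}, with $\#\Gamma=N$. As $\Psi_\La\ge1$ and $\sigma\sqrt{\log(1/\sigma)}\le1$, it suffices to show that $\Psi_\La(A)\gtrsim\sigma d$ whenever $\sigma N\ge e^{Cd^2}$, where $C$ is a large constant. Take $D,p,\nu_i,\theta_j$ from Lemma \ref{hash} with $s=2$.

We first shorten the atom. Put $\ell':=\ell/(10D)$. The elements of $\Gamma$ of rank $10D+1,20D+1,\dots$ form a $1/\ell'$-separated set $\Gamma'\subset[1/\ell',\infty)$. Cut $h$ into $10D$ pieces $h_r$ supported in intervals of length $\ell'$. The numbers $t_r:=\|h_r\|_1+(10D)^{-1}$ sum to at most $2$. Hence one of the $(A,\ell')$-atoms $h'=h_r/t_r$ is such that $|\hat h'|$ has average at least $\sigma/2$ over $\Gamma'$. Then $|\hat h'|\ge\sigma/4$ on a proportion at least $\sigma/4$ of $\Gamma'$.

Write $n\ell'=k_n+\beta_n$ with $k_n\in\Z$ and $0\le\beta_n<1$. The $k_n$, $n\in\Gamma'$, are distinct. By pigeonholing, there are $\beta$ and $\Gamma''\subset\Gamma'$ with $\#\Gamma''\gtrsim\sigma N/D^2$ such that
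$$|\hat h'(n)|\ge\sigma/4\quad\text{and}\quad|\beta_n-\beta|\le(1000D)^{-1}\qquad(n\in\Gamma'')\,.$$
Let $\delta:=(200p)^{-1}$. For $C$ large, $\#\Gamma''>\delta^{-2}$.

The function $\psi(x):=(1-\|x\|/\delta)_+$ has nonnegative Fourier coefficients with sum $1$, and $\hat\psi(0)=\delta$. For all $t$ and $x$,
$$\sum_{n\in\Gamma''}\psi(k_nt-x)\ge\delta\,\#\Gamma''-\sum_{r\ne0}\hat\psi(r)\Big|\sum_{n\in\Gamma''}e(rk_nt)\Big|\,.$$
The last sum has mean at most $(\#\Gamma'')^{1/2}$ in $t$. So for some $t$ the left side is positive for every $x$. We can thus choose $n_i\in\Gamma''$ with $\|k_{n_i}t-\nu_i/p\|\le\delta$. Set
$$x_j:=(5j+\{p\theta_jt\})\ell'\,,\qquad\zeta_j:=e(\beta x_j/\ell')\,,$$
where $\{\cdot\}$ is the fractional part. Since $p\theta_j$ is an integer in $[0,p)$,
$$\|n_ix_j-\beta x_j/\ell'-\nu_i\theta_j\|\le p\delta+\frac{5D}{1000D}=\frac1{100}\,.$$
Lemma \ref{one}, applied to $h'$, gives $\Psi_\La(A)\gtrsim\sigma d$.
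\end{proof}

\subsection{Parts i) and ii)}

\begin{proof}[Proof of i)]
We claim that
\beq\label{chang}
N_\La(A,\sigma)\lesssim\sigma^{-1}N_\La(A',\tfrac12)
\eeq
for some $A'$ with $\log\log(10+A')\lesssim\log\log(10+A)+\log(1/\sigma)$. Given this, \eqref{main} shows that a bound $(\log\log(10+A))^\gamma$ for $\log N_\La(A,\frac12)$ implies the same bound for $\Psi_\La(A)$, up to a constant. Conversely, \eqref{main} gives $\log N_\La(A,\frac12)\lesssim\Psi_\La(A)^2$. This proves i).

For \eqref{chang} we use Chang's argument \cite{Ch}. Let $\Gamma$, $h$, $\ell$ satisfy \eqref{defN}, with $h$ supported in $[0,\ell]$, and write $n\ell=k_n+\beta_n$ as above. On a set $\Gamma'\subset\Gamma$ of size $\gtrsim\sigma\,\#\Gamma$ we have $|\beta_n-\beta|\le\sigma/100$ for a fixed $\beta$. The function $u(x):=\ell h(\ell x)e(-\beta x)$ on $[0,1]$ satisfies $|\hat u(k_n)|\ge\sigma/2$ for $n\in\Gamma'$.

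Let $\Delta$ be a maximal subset of $\{k_n:n\in\Gamma'\}$ admitting no nontrivial linear relation with coefficients $0,\pm1$, and let $r=\#\Delta$. Rudin's inequality states that $\|\sum_{k\in\Delta}c_ke(k\cdot)\|_q\lesssim\sqrt q\,\|c\|_{\ell^2}$ for $q\ge2$. Taking $q=\log(10A)$, we get
$$\sigma r\lesssim\|u\|_{q'}\sqrt{qr}\lesssim\sqrt{qr}\,,\qquad\text{so}\qquad r\lesssim\sigma^{-2}\log(10A)\,.$$
The set $X$ of $x\in[0,1]$ with $\|kx\|\le(100(r+1))^{-1}$ for all $k\in\Delta$ has measure at least $1/A'$, where $A':=(100(r+1))^r$. By the maximality of $\Delta$, $\|k_nx\|\le\frac1{100}$ for all $x\in X$ and $n\in\Gamma'$. Hence the $(A',\ell)$-atom $e(\beta x/\ell)\chi_X(x/\ell)/(\ell|X|)$ has Fourier transform of modulus at least $\frac12$ on $\Gamma'$.
\end{proof}

\begin{proof}[Proof of ii)]
Fix a Schwartz function $\eta$ with $|\eta|\ge1$ on $[0,1]$ and with $\hat\eta$ supported in $(-\frac12,\frac12)$. Let $\Gamma$ be finite, $\ell^{-1}$-separated and lacunary of order $d$. We claim that, for $q\ge2$ and $|c_n|=1$,
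\beq\label{Lq}
\Big\|\eta(\cdot/\ell)\sum_{n\in\Gamma}c_ne(n\cdot)\Big\|_{L^q(\R)}\le C(Cq)^d\ell^{1/q}(\#\Gamma)^{1/2}\,.
\eeq
This is clear for $d=0$. For the inductive step choose $2^{k_0}\in[\ell^{-1},2\ell^{-1})$. At most four $n\in\Gamma$ satisfy $|n-\xi_0|<2^{k_0}$. Group the others according to the intervals $\xi_0\pm[2^k,2^{k+1})$, $k\ge k_0$, treating the two signs separately. The resulting functions $u_k$ have spectra in $\{2^{k-1}\le|\xi-\xi_0|\le2^{k+2}\}$. The smooth Littlewood--Paley square function has norm $O(q)$ on $L^{q'}$, so duality and Minkowski's inequality give
$$\Big\|\sum_ku_k\Big\|_q\lesssim q\Big(\sum_k\|u_k\|_q^2\Big)^{1/2}\,.$$
Applying the inductive hypothesis to each $u_k$ proves \eqref{Lq}.

If $\Gamma\subset\La$ and $h$ satisfy \eqref{defN}, then H\"older's inequality, \eqref{Lq} and the bound $\|h\|_{q'}\le(A/\ell)^{1/q}$ give $\sigma(\#\Gamma)^{1/2}\le CA^{1/q}(Cq)^d$. With $q=\log(10A)$ this becomes
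$$N_\La(A,\sigma)\le\sigma^{-2}\big(C\log(10A)\big)^{2d}\,.$$
The first assertion now follows from \eqref{main}.

For the converse, use Lemma \ref{hash} with $s=\lfloor\log_2A/(26d^2)\rfloor$. Then $p\le A$ and $\log s\gtrsim\log\log A$. Let $\ell\le(10D)^{-1}$ be a power of $2$, and apply Lemma \ref{one} with
$$h=\frac A\ell\chi_{[0,\ell/A]}\,,\quad n_i=\frac{\nu_i}\ell\in\La_d\,,\quad x_j=(5j+\theta_j)\ell\,,\quad\zeta_j=1\,,\quad\sigma=\frac12\,.$$
It gives $\Psi_{\La_d}(A)\gtrsim d\log s$.
\end{proof}

\section{The proofs of Theorems \ref{exact} and \ref{full}}

Both divergence results come from one construction, a variant of the Cantor multi-tower embedding of \cite{L2}. We arrange that many pieces of a function contribute to the \textit{same} partial sum, and that their contributions behave like independent random variables with tails of order $1/t$. A sum of such variables gains a logarithm.

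\subsection{A single tower}
Let $B\ge2$ be an integer, to be fixed in Lemma \ref{tower}, and put $\rho:=3B$. Let $U$ be a good $D\times D$ matrix and let $L\ge1$. The \textit{tower} with parameters $(U,L)$ on a base interval $Q_0$ is defined as follows.
\begin{itemize}
\item The base is the only \textit{core} of generation $0$.
\item For $1\le l\le L$, cut each core of generation $l-1$ into $\rho D$ equal intervals, numbered $k=0,\dots,\rho D-1$. For $0\le j<D$, the interval numbered $B(D+j)$ is a core of generation $l$ and \textit{index} $j$.
\item Each of the other intervals is a \textit{gap}. It has \textit{type} $(l,k)$, generation $l$, and index $i=\lfloor k/B\rfloor\bmod D$.
\item The middle thirds of the cores of generation $L$ are the \textit{cells}. For a cell $X$, let $j_l(X)$ be the index of the core of generation $l$ containing $X$.
\end{itemize}
The cores of generation $l$ fill a proportion $\rho^{-l}$ of the base. A cell lies in the middle third of every core containing it. Let $\mu$ be $3\rho^L$ times Lebesgue measure on the union of the cells. Then $\mu(Q)=\rho^l|Q|$ for each core $Q$ of generation $l$.

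\begin{lemma}\label{tower}
There is an absolute $B$ such that, for all sufficiently large $D$, one can assign a real number $Y(\tau)$ to each type $\tau$ with the following properties.

a) Let $y$ lie in a gap of type $\tau$, generation $l$ and index $i$. If $|\gamma-U(i,j_l(X))|\le1/B$ on each cell $X$, then
$$\Re\int\frac{\gamma(x)}{y-x}\,d\mu(x)\ge Y(\tau)\,.$$

b) If $\tau$ is the type of a point chosen uniformly from the union of the gaps, then $\mathbb EY\gtrsim L\log D$ and $\mathbb EY^2\lesssim\rho^L\log^2D$.
\end{lemma}

\begin{proof}
Until $B$ is chosen, all constants are independent of it. Let $\tau=(l,k)$ and $i':=\lfloor k/B\rfloor-D\in[-D,2D)$. Let $Q\ni y$ be the core of generation $l-1$, and put $u:=|Q|/(3D)$.

The subcore of $Q$ of index $j$ has mass $3\rho^{l-1}u$. For $x$ in its cells,
$$\Big|\frac{y-x}u-(i'-j)\Big|\le1\,,\qquad\frac{|y-x|}u\ge\frac1{3B}\,.$$
For $1\le l'<l$, the siblings of the core of generation $l'$ containing $y$ contribute $O(\rho^{l'-1}\log D)$ to the integral. Summing over $l'$, the complement of $Q$ contributes $\rho^{l-1}O(B^{-1}\log D)$. Hence a) holds with
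$$Y(\tau):=3\rho^{l-1}\Big(\Re\sum_{j\ne i'}\frac{U(i,j)}{i'-j}-C\big(B+B^{-1}\log D\big)\Big)\,.$$

The gaps of type $(l,k)$ fill a proportion $\rho^{-l}/D$ of the base. Each $i'\in[0,D)$ arises from $B-1$ types of generation $l$, and for these $i=i'$. The other $i'$ arise from $B$ types each, and the sum of $|i'-j|^{-1}$ over all such $i'$ and all $j$ is $O(D)$. Since $U$ is good, we get for each $l$
$$\sum_k\frac{\rho^{-l}}DY(l,k)\ge\frac14\log D-C'\big(B+B^{-1}\log D\big)\ge\frac18\log D\,,$$
on choosing first $B$ and then $D$ large. The gaps fill at least half of the base, and $|Y(l,k)|\lesssim\rho^l\log D$. Both estimates in b) follow by summing in $l$.
\end{proof}

\subsection{Nested towers}
Set $D_m:=2^{2^{m-2}}$. Let $\M$ be a finite set of integers, all larger than a large absolute constant $m_*$. For $m\in\M$, let $U_m$ be a good $D_m\times D_m$ matrix and let $\varphi_m\ge0$ be a nonzero simple function on $\TT$. We assume that the $\varphi_m$ have disjoint supports. Put
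$$\alpha_m:=\int\varphi_m\,,\quad a_m:=\alpha_m\log D_m\,,\quad a:=\sum_{m\in\M}a_m\,,\quad H:=\sum_{m\in\M}a_m\log\frac{2a}{a_m}\,.$$
Let $L_m$ be the least integer with $\rho^{L_m}\ge2a/a_m$. We assume that
\beq\label{height}
L_m\le m\qquad(m\in\M)\,.
\eeq

An \textit{$m$-tower} is a tower with parameters $(U_m,L_m)$. Fix an interval $J$ with $|J|\le\frac12$, and build on it the $m$-tower for the largest $m\in\M$. On each of its gaps build the tower for the next element of $\M$, and continue in this way. The gaps of the last towers are the \textit{leaves}. Cells and leaves are pairwise disjoint, and each leaf is at positive distance from all cells.

Each leaf has a \textit{word} $w=(w_m)_{m\in\M}$, where $w_m$ is the type of the gap of an $m$-tower containing it. In the same way, the base of an $m$-tower determines a \textit{prefix} $(w_{m'})_{m'>m}$.

A \textit{coding} consists of a torus $\TT^r$, a nonzero vector $v(w)\in\Z_{\ge0}^r$ for each word $w$, and a Riemann integrable function $F_X$ on $\TT^r$ for each cell $X$. For a cell $X$ of an $m$-tower we require:
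\begin{itemize}
\item[(C1)] $|F_X|$ is constant on each of finitely many boxes and vanishes elsewhere, and $|\{|F_X|=t\}|=3\rho^{L_m}|\{\varphi_m=t\}|$ for all $t>0$. In particular $\|F_X\|_1=3\rho^{L_m}\alpha_m$.
\item[(C2)] If $w$ does not extend the prefix of this tower, then $\widehat{F_X}(v(w))=0$.
\item[(C3)] If $w$ extends that prefix, and $w_m$ has generation $l$ and index $i$, then
$$\big|\widehat{F_X}(v(w))/\|F_X\|_1-U_m(i,j_l(X))\big|\le1/B\,.$$
\end{itemize}

\begin{prop}\label{nest}
Suppose that a coding is given. If $\mathbf n=(n_1,\dots,n_r)\in\N^r$ has $n_1$ and all ratios $n_{k+1}/n_k$ sufficiently large, then
$$h(x):=\sum_X\chi_X(x)F_X(x\mathbf n)$$
satisfies $h\prec\sum_m\varphi_m$, and $\max_w|S_{v(w)\cdot\mathbf n}h|\ge cH$ on a subset of $J$ of measure at least $c|J|$. Here $c>0$ is absolute.
\end{prop}

\begin{proof}
Let $n_1$ and the ratios tend to infinity. Then $|v\cdot\mathbf n|\to\infty$ for each nonzero $v\in\Z^r$. By the Riemann--Lebesgue lemma, $(x,x\mathbf n)$ becomes equidistributed in $J\times\TT^r$.

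The cells of the $m$-towers have total measure at most $|J|/(3\rho^{L_m})$. By (C1), for each of the finitely many nonzero values $t$ of $|h|$, the limit of $|\{|h|=t\}|$ is at most $\frac12|\{\sum\varphi_m=t\}|$. So eventually $h\prec\sum\varphi_m$.

For $y$ in a leaf with word $w$, equidistribution also gives
$$T_{\pm v(w)\cdot\mathbf n}h(y)\longrightarrow T^\pm(y):=\sum_X\widehat{F_X}(\pm v(w))\int_X\frac{dx}{y-x}\,.$$
By equicontinuity, the convergence is uniform on the leaf.

We estimate $\Re T^+(y)$. By (C3) and Lemma \ref{tower}, the $m$-tower whose base contains $y$ contributes at least $\alpha_mY_m(w_m)$, where $Y_m$ is the function supplied by that lemma.

By (C2), another $m$-tower contributes only if it has the same prefix. In that case there is $m'>m$ such that $y$ and this tower lie in distinct gaps $V,V'$ of the same type in one $m'$-tower. Such a $V'$ is a translate of $V$ by $k\rho D_{m'}|V|$, where $k$ is an integer with $1\le|k|\le(\rho D_{m'})^{L_{m'}}$. The measures $\mu$ of the $m$-towers inside $V'$ have total mass at most $|V|$. By \eqref{height}, all the other $m$-towers together contribute
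$$\lesssim\alpha_m\sum_{m'>m}\frac{L_{m'}\log D_{m'}}{D_{m'}}\lesssim\alpha_m\,.$$
Since $\sum\alpha_m\lesssim2^{-m_*}H$, we obtain
$$\Re T^+(y)\ge Z(w)-C2^{-m_*}H\,,\qquad Z(w):=\sum_m\alpha_mY_m(w_m)\,.$$

The leaves fill at least half of $J$, because $\sum\rho^{-L_m}\le\frac12$. All gaps of the $m$-towers carry similar copies of one configuration. So for $y$ uniform in the union of the leaves, the $w_m$ are independent, each with the law in Lemma \ref{tower}\,b). Consequently
$$\mathbb EZ\gtrsim\sum_ma_mL_m\gtrsim H\,,\qquad\operatorname{Var}Z\lesssim\sum_ma_m^2\rho^{L_m}\lesssim a^2\lesssim H^2\,.$$
By the Paley--Zygmund inequality, $Z\ge\frac12\mathbb EZ$ on a family of leaves of total measure $\gtrsim|J|$. If $m_*$ is large, then $|T^+|\gtrsim H$ on these leaves.

Finally, $T^\pm$ are uniformly continuous on each leaf and $v(w)\cdot\mathbf n\to\infty$. Also $\|h\|_1\lesssim2^{-m_*}H$. So \eqref{kernel} and \eqref{half} show that eventually $|S_{v(w)\cdot\mathbf n}h|\gtrsim H$ on a third of each of these leaves.
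\end{proof}

The next lemma passes from such functions to a single divergent series.

\begin{lemma}\label{baire}
Let $f\in L^1(\TT)$ and $c>0$. Suppose that for all $T,b>0$ and every dyadic $J$ with $|J|\le\frac12$ there is $h\prec f\chi_{\{|f|>b\}}$ with $|J\cap\{S_\La h>T\}|\ge c|J|$. Then $S_\La g=\infty$ a.e. for some $g\prec f$.
\end{lemma}

\begin{proof}
By Fatou's lemma, $\mathcal O:=\{g:g\prec f\}$ is closed in $L^1$, and
$$\mathcal O_{J,T}:=\{g\in\mathcal O:\ |J\cap\{S_\La g>T\}|>c|J|/3\}$$
is open in $\mathcal O$. We show that it is dense.

Given $g\in\mathcal O$ and $b$, take $h$ as in the hypothesis and let $\delta:=|\{|f|>b\}|$. Obtain $g_0$ from $g$ by setting it to zero on $\{h\ne0\}$ and on a set of measure $\delta$ where $|g|$ is largest. Then
$$|\{|g_0|>t\}|\le(|\{|f|>t\}|-\delta)_+\,,\qquad|\{|h|>t\}|\le\min(\delta,|\{|f|>t\}|)\,.$$
So both functions $g_0\pm h$ lie in $\mathcal O$, and they tend to $g$ in $L^1$ as $b\to\infty$. One of them lies in $\mathcal O_{J,T}$, because $S_\La h\le\max_\pm S_\La(g_0\pm h)$.

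By Baire's theorem, some $g$ lies in $\mathcal O_{J,T}$ for all $J$ and all $T\in\N$. The set $\{S_\La g=\infty\}$ then has density at least $c/3$ in every $J$, so it has full measure.
\end{proof}

\subsection{Proof of Theorem \ref{exact}}
Assume \eqref{entropy} and let $g\prec f$. After replacing $|f|$ by an equimeasurable function, we may suppose that $|g|\le|f|$. Write $g=\sum_{m\ge0}g_m$, where $g_m=g\chi_{E_m}$ for $m\ge1$ and $g_0$ is bounded. Put $c_m:=b_m+2^{-m}$. By part i) of the Main Theorem, for $m\ge1$
$$\|S_\La g_m\|_{1,\infty}\le2^{-m}c_m\,\Psi_\La\big(4^m\exp(e^{2^{m+1}})\big)\lesssim c_m\,.$$
Hence $\int\min(1,S_\La g_m)\lesssim c_m\log(e+1/c_m)$, which is summable. So $\sum_mS_\La g_m<\infty$ a.e. Carleson's theorem for each $g_m$ and dominated convergence for series give $S_ng\to g$ a.e. along $\La$.

Now suppose that \eqref{entropy} fails, and let $\La$ be any infinite set. We verify the hypothesis of Lemma \ref{baire}. Choose simple functions $0\le\varphi_m\le|f|\chi_{E_m}$ with $a_m=\min(1,b_m/10)$. Discard the indices with $a_m<2^{-m}$. The series $\sum a_m\log(e+1/a_m)$ over the remaining indices still diverges.

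Given $T$ and a large $m_0$, let $\M$ consist of the remaining indices in $[m_0,m_1]$, where $m_1$ is the first value for which $H\ge T$. Such a value exists: if $a_*$ is the first term, then $2a/a_m\ge\max(2,2a_*/a_m)$, so $H\to\infty$ with $m_1$. Since always $H\ge a\log2$, minimality gives $a\le2T+1$. Thus \eqref{height} holds if $m_0$ is large in terms of $T$.

Let $U_m$ be the sign matrix. For the coding, use one coordinate $t_w$ for each word $w$, and let $v(w)$ be the corresponding basis vector. Let $X$ be a cell of an $m$-tower. The number of words extending its prefix is at most
$$\prod_{m'\in\M,\ m'\le m}\rho D_{m'}L_{m'}\le\prod_{m'\in\M,\ m'\le m}D_{m'}^2\le2^{2^m}\,.$$
For each such word impose the condition $|e(-t_w)-U_m(i,j_l(X))|\le1/B$, with $l,i$ as in (C3). This defines a box of measure at least $(\pi B)^{-2^{2^m}}$. For $m_0$ large,
$$3\rho^{L_m}|\{\varphi_m\ne0\}|\le3\rho^m\|f\|_1\exp(-e^{2^m})\le(\pi B)^{-2^{2^m}}\,.$$
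We can therefore choose $F_X\ge0$ that satisfies (C1), is supported in this box, and depends only on the constrained coordinates. Then (C2) and (C3) hold.

Apply Proposition \ref{nest} with all entries of $\mathbf n$ in $\La$. It gives $h\prec\sum\varphi_m$ with $S_\La h\ge cT$ on a proportion $c$ of $J$. For $m_0$ large, $h\prec f\chi_{\{|f|>b\}}$. Lemma \ref{baire} completes the proof.\qed

\subsection{Proof of Theorem \ref{full}}
For $t\ge100$ let
$$\psi_0(t):=\sqrt{\log t\,\log\log\log t}\,,\qquad\epsilon(t):=\sup_{s\ge t}\frac{\Phi(s)}{s\psi_0(s)}\,.$$
Put $\psi(t):=1+\sup_{100\le s\le t}\epsilon(s)\psi_0(s)$, with $\psi=1$ on $[0,100)$. This function is nondecreasing, doubling and $o(\psi_0)$, and $\Phi(t)\lesssim_\Phi1+\int_0^t\psi$. Replacing $\Phi$ by $\int_0^t\psi$, we may assume that $\Phi$ is convex and doubling, with $\Phi(0)=0$ and $\Phi(t)\ge t$.

Fix $T$ and let $K$ be large. Take
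$$\M=\{K+1,\dots,2K\}\,,\qquad a_m=\frac T{K\log(2K)}\,,\qquad\alpha_m=\frac{a_m}{\log D_m}\,.$$
Then $H=T$, all $L_m$ equal a number $L\approx\log K$, and \eqref{height} holds. The functions $\varphi_m$ will be specified below. Let $U_m(i,j)=e(-\nu_i\theta_j)$ and $p_m$ be given by Lemma \ref{hash} with $s=2$ and $d=2^{m-2}$, so that $\log p_m\approx4^m$. We suppress the dependence of $\nu_i$ and $\theta_j$ on $m$.

Number the types $\tau$ of an $m$-tower by distinct integers $z(\tau)\in[1,\rho D_mL]$. For a type $\tau$ of generation $l$ and index $i$, and for a cell $X$ of an $m$-tower, put
$$\kappa_m(\tau):=\nu_ip_m^{l-1}+z(\tau)p_m^L\,,\qquad\vartheta(X):=\sum_{l'=1}^L\theta_{j_{l'}(X)}\,p_m^{1-l'}\,.$$
The integers $\kappa_m(\tau)$ are distinct and lie in $[1,p_m^{L+1}]$. In the product $\kappa_m(\tau)\vartheta(X)$, the terms involving $z(\tau)$ and those with $l'<l$ are integers. Therefore
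\beq\label{digits}
\|\kappa_m(\tau)\vartheta(X)-\nu_i\theta_{j_l(X)}\|\le2\nu_i/p_m\le2p_m^{-1/4}\,.
\eeq

For the coding, use one coordinate $t_m$ for each $m\in\M$, and let $v(w):=(\kappa_m(w_m))_m$. Let $X$ be a cell of an $m$-tower with prefix $(\tau_{m'})_{m'>m}$. Let $R_X$ be the box
$$\|t_m-\vartheta(X)\|\le p_m^{-L-2}\,,\qquad\|t_{m'}\|\le p_{m'}^{-L-2}\quad(m'\in\M,\ m'<m)\,.$$
Its measure $\beta_m$ satisfies $\exp(-CL4^m)\le\beta_m\le1/p_m$. Define
$$F_X(t):=A_m\,\chi_{R_X}(t)\,e\Big(\sum_{m'>m}\kappa_{m'}(\tau_{m'})t_{m'}\Big)\,,\qquad A_m:=\frac{3\rho^L\alpha_m}{\beta_m}\,.$$
Let $\varphi_m$ equal $A_m$ on a set of measure $\beta_m/(3\rho^L)$ and $0$ elsewhere, these sets being disjoint. Then (C1) holds. Integration in the variables $t_{m'}$, $m'>m$, gives (C2), since each $\kappa_{m'}$ is injective. Condition (C3) follows for large $K$ from \eqref{digits}, since on $R_X$ the phase $\sum_{m'\le m}\kappa_{m'}(w_{m'})t_{m'}$ is within $\sum_{m'\in\M}1/p_{m'}$ of $\kappa_m(w_m)\vartheta(X)$ modulo $1$.

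Set $\varphi:=\sum_m\varphi_m$, which does not depend on $J$. By Proposition \ref{nest}, for every $J$ there is $h\prec\varphi$ with $S_\N h\ge cT$ on a proportion $c$ of $J$.

We now estimate the size of $\varphi$. As $K\to\infty$, we have $\min_mA_m\to\infty$, and the measure of the support of $\varphi$ tends to zero. Moreover $\log A_m\lesssim4^m\log K$ and $\log\log\log A_m\lesssim\log K$. Hence
$$\sum_{m\in\M}\alpha_m\psi_0(A_m)\lesssim\sum_{m\in\M}\alpha_m2^m\log K\lesssim T\,.$$
Since $\Phi(t)=o(t\psi_0(t))$, it follows that $\int\Phi(\varphi)\to0$ as $K\to\infty$.

For each $T\in\N$ we may thus choose $\varphi=\varphi^{(T)}$ whose nonzero values exceed $T$, whose support has measure at most $2^{-T}$, and with $\int\Phi(\varphi^{(T)})\le2^{-T}$. Let $f$ be a sum of disjointly supported rearrangements of the $\varphi^{(T)}$. Then $\int\Phi(f)\le1$, and Lemma \ref{baire} gives $g\prec f$ with $S_\N g=\infty$ a.e.

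To pass from almost every point to every point, we use the dichotomy in \cite[Chapter II, Section 3]{Ka}. It concerns a homogeneous Banach space on $\TT$ that contains $C(\TT)$ and whose norm is invariant under multiplication by characters. If some function in the space has a Fourier series diverging on a set of positive measure, then some function in the space has unbounded partial sums at every point. Since $\Phi$ is convex and doubling, $\Phi(L)$ is such a space.\qed

\section{Remarks}

1) Condition \eqref{entropy} describes Lie's space $\W$. Recall that $f\in\W$ if it is an a.e. absolutely convergent sum of bounded functions $f_j$ with
$$\sum_j(1+\log j)\,\|f_j\|_1\log\log\Big(10+\frac{\|f_j\|_\infty}{\|f_j\|_1}\Big)<\infty\,.$$
If \eqref{entropy} holds, list the pieces $f\chi_{E_m}$ in decreasing order of $c_m=b_m+2^{-m}$. The $j$-th of these numbers is $O(1/j)$, and so $f\in\W$. Conversely, $\W$ is rearrangement invariant and $S_\La:\W\to L^{1,\infty}$ for lacunary $\La$ by \cite{L1}. So Theorem \ref{exact} forces \eqref{entropy} for every $f\in\W$.

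With the closed graph theorem, this shows that for thin $\La$ a rearrangement invariant quasi-Banach space contained in $L^1$ is mapped by $S_\La$ into $L^{1,\infty}$ if and only if it is contained in $\W$. The space $L\log\log L\log\log\log\log L$ corresponds to the strictly stronger condition $\sum b_m\log(m+1)<\infty$.

\medskip
2) Several ingredients have antecedents.
\begin{itemize}
\item Keeping only the relevant frequencies on each stopping interval is the idea of the multi-frequency decomposition of \cite{NOT}. It was used for Walsh series in \cite{DL}, \cite{DP}, and recently in \cite{WXY}, which characterizes the sequences along which all Walsh--Fourier series converge a.e.
\item Smoothly truncated local expansions and a multiscale Zygmund condition appear in \cite{BCD}, for Fourier multipliers. Our Lemma \ref{energy} gains a factor $\sigma$, which is why a count of large coefficients suffices and no Zygmund inequality is needed.
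\item Realizing the sign matrix by characters is the classical route to divergence. Doing so digit by digit comes from \cite{ko0}, \cite{Bo} and \cite{Ga}. For $s=2$, Lemma \ref{hash} is a randomized counterpart of \cite[Proposition 2.2]{Ga}. The dense dilates in Section 4.2 are of the kind studied in \cite{AP}.
\item The gain of a logarithm from nested Cantor structures is due to Lie \cite{L2}. The additional point behind Theorem \ref{full} is that $L$ generations multiply the mean contribution of a tower by $L$, but multiply $\sqrt{\log A_m}$ only by $\sqrt L$.
\end{itemize}

\medskip
3) The upper bound in \eqref{main} is attained by the sets $\La_d$ in the range given in ii). We do not know whether it is attained by every $\La$. For this reason, part i) characterizes the sets satisfying \eqref{lie} only up to the power of $\log\log$. For the full sequence, the order of $\Psi_\N(A)$ between $\sqrt{\log A}$ and $\log A$ remains open. Theorem \ref{full} shows that $L\sqrt{\log L}$ is not a convergence class, even if the smaller order turns out to be the true one.

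\end{document}
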